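\documentclass[10pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Rn{\mathbb{R}^n}
\def\E{\mathbb{E}}
\def\A{\mathcal{A}}
\def\D{\mathcal{D}}
\def\M{\mathcal{M}}
\def\T{\mathcal{T}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\CMO}{CMO}

\begin{document}

\title{The range of the Jacobian via compensated compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we settle the surjectivity problem for the Jacobian, that is, for the multilinear singular integral $\det(R_jf_i)$. Let $n\ge2$ and $\frac{n}{n+1}<p<\infty$. We prove that the Jacobian does not map $\dot W^{1,np}(\Rn;\Rn)$ onto the Hardy space $H^p(\Rn)$. This answers a question of Coifman, Lions, Meyer, and Semmes $(p=1)$ and disproves a conjecture of Iwaniec $(1\le p<\infty)$. In fact, a generic continuous function which changes sign is not the distributional Jacobian of any $W^{1,q}$ map with $q>\frac{n^2}{n+1}$. On the other hand, every element of $H^p(\Rn)$ is the sum of two Jacobians, with the natural bounds. Both results allow the components to have different exponents. As an application, the weak factorization of Coifman, Rochberg, and Weiss can be achieved with $2n$ terms.

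The proofs rest on (i) a lower bound for the energy needed to produce a small oscillation of the Jacobian, which is carried across scales by compactness and accumulated along a random walk; (ii) a folding map at which the linearized equation is solvable on an arbitrary bounded open set; and (iii) a Newton iteration with Lipschitz truncation.
\end{abstract}

\maketitle

\section{Introduction}

Multilinear singular integrals entered harmonic analysis through Calder\'on's commutators and the work of Coifman and Meyer \cite{CM}. For standard kernels, their boundedness is characterized by the $T1$ theorems of David and Journ\'e \cite{DJ} and of Grafakos and Torres \cite{GT}. The study of compactness began with Uchiyama's theorem \cite{Uch} that the commutator $[b,R_j]$ with a Riesz transform is compact exactly when $b\in\CMO(\Rn)$; see \cite{BT, HLTY} for bilinear and off-diagonal versions. A compact $T1$ theorem was found by Villarroya \cite{Vil}. Its bilinear form is due to Cao, Liu, Si, and Yabuta \cite{CLSY} and, independently, to Fragkos, Green, and Wick \cite{FGW}; see also \cite{Li}.

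Our starting point is the observation in \cite{CLSY} that a nonzero translation invariant bilinear operator is never compact. Such an operator may still become compact when its output is tested against a $\CMO$ function. The model example on $\R^2$ is
\[
\mathcal J(g,h):=R_1g\,R_2h-R_2g\,R_1h ,
\]
for which
\begin{equation}\label{eq:Tb}
\int_{\R^2} b\,\mathcal J(g,h)=\langle T_bg,h\rangle,\qquad T_b:=R_1[b,R_2]-R_2[b,R_1].
\end{equation}
More generally, $\det(R_jf_i)$ on $\Rn$ is the Jacobian $Ju=\det Du$ of the map with $\partial_ju^i=R_jf_i$. The compactness of $T_b$ for $b\in\CMO(\R^2)$ expresses the weak continuity of the Jacobian, which is the basic instance of compensated compactness.

The central question about this operator concerns its range. On the line, the Riesz factorization theorem shows that every function in $H^1(\R)$ has the form $g\,Hh+h\,Hg$ with $g,h\in L^2(\R)$, where $H$ is the Hilbert transform. In higher dimensions, Coifman, Rochberg, and Weiss \cite{CRW} obtained a substitute with infinitely many terms. Following M\"uller \cite{Mul}, Coifman, Lions, Meyer, and Semmes \cite{CLMS} proved that $J$ maps $\dot W^{1,np}(\Rn;\Rn)$ into $H^p(\Rn)$ for $p>\frac n{n+1}$, and that every $H^1$ function is an infinite sum of Jacobians. They asked:
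\[
\text{is every } f\in H^1(\Rn)\text{ the Jacobian of a single map in }\dot W^{1,n}(\Rn;\Rn)?
\]
Iwaniec \cite{Iwa} conjectured that $J:\dot W^{1,np}\to H^p$ is onto, and even has a continuous right inverse, for all $1\le p<\infty$. Here $H^p=L^p$ for $p>1$.

Hyt\"onen \cite{Hyt} used commutator bounds to extend the representation by infinite sums to $p>1$. Lindberg \cite{Lin} showed that surjectivity fails on the inhomogeneous space $W^{1,np}$, for reasons of scaling. Guerra, Koch, and Lindberg obtained non-existence results under a Dirichlet condition \cite{GKL1}, and showed that surjectivity in the original problem is equivalent to an a priori estimate \cite{GKL2}. See \cite{Lin2} for an approach to the planar case through commutators, and \cite{CDK, DM} for the existence theory with smooth data. Let us point out three difficulties.

First, since infinite sums of Jacobians fill $H^p$, no linear functional can detect a failure of surjectivity. Any obstruction has to be nonlinear.

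Second, Burago and Kleiner \cite{BK} and McMullen \cite{McM} constructed positive continuous functions which are not Jacobians of bi-Lipschitz maps. Their arguments force the gradient to be large only on very small sets, and give no lower bound for an integral norm of the gradient.

Third, the usual ways of constructing solutions are not available. The pointwise equation $\det Du=f$ can be solved by convex integration in $W^{1,q}$ with $q<n$ \cite{KRW}, but this relies on the failure of weak continuity. Solutions for separate atoms cannot be added when their supports overlap. Perturbation arguments are obstructed by the fact that $\Div X=f$ need not have a Lipschitz solution for bounded $f$ \cite{McM}.

In this paper we show that one Jacobian never suffices and that two always do.

\subsection{The main theorem}
Throughout, $n\ge2$ and functions are real-valued. We call $\vec p=(p_1,\dots,p_n)\in(1,\infty)^n$ \emph{admissible} if
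\[
\frac1p:=\frac1{p_1}+\dots+\frac1{p_n}<1+\frac1n .
\]
For a cube $Q$, let $W^{1,\vec p}(Q)$ consist of the maps $u=(u^1,\dots,u^n)$ with $u^i\in W^{1,p_i}(Q)$. Let $\dot W^{1,\vec p}(\Rn)$ consist of the locally integrable maps with $\nabla u^i\in L^{p_i}(\Rn)$. We write $Ju$ for the distributional Jacobian (cf. Lemma \ref{lem:minor}). It is the pointwise determinant when $p\ge1$. Set $Q_0:=(0,1)^n$.

\begin{theorem}\label{thm:main}
For an integer $N\ge1$, the following are equivalent:
\begin{enumerate}
\item[\textup{(a)}] $N\ge2$.
\item[\textup{(b)}] For all admissible $\vec p$, every $f\in H^p(\Rn)$ can be written as $f=Ju_1+\dots+Ju_N$ with $\|\nabla u_l^i\|_{L^{p_i}}\lesssim\|f\|_{H^p}^{p/p_i}$ for all $i$ and $l$.
\item[\textup{(c)}] For some admissible $\vec p$, every $f\in H^p(\Rn)$ is a sum of $N$ Jacobians of maps in $\dot W^{1,\vec p}(\Rn)$.
\item[\textup{(d)}] For every $f\in C(\overline{Q_0})$ there is an admissible $\vec p$ such that $f$ is a sum of $N$ Jacobians of maps in $W^{1,\vec p}(Q_0)$.
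\end{enumerate}
\end{theorem}

With $N=1$ and $p_1=\dots=p_n=np$, this gives a negative answer to the question of \cite{CLMS} and disproves the conjecture of \cite{Iwa}, in every dimension and for every exponent. We will prove
\[
\text{(a)}\Longrightarrow\text{(b)}\Longrightarrow\text{(c)}\Longrightarrow\text{(d)}\Longrightarrow\text{(a)}.
\]
The implication $\text{(b)}\Longrightarrow\text{(c)}$ is immediate. So is $\text{(c)}\Longrightarrow\text{(d)}$, since $f\in C(\overline{Q_0})$ has a continuous compactly supported extension with integral zero, which belongs to $H^p(\Rn)$. The other two implications are the theorems below.

\subsection{Non-solvability of the Jacobian equation}
The implication $\text{(d)}\Longrightarrow\text{(a)}$ holds in a stronger form.

\begin{theorem}\label{thm:one}
Let $\mathcal U$ be the open subset of $C(\overline{Q_0})$ consisting of the functions which take both signs. For all $f$ in a residual subset of $\mathcal U$, the equation $Ju=f$ has no solution in $W^{1,\vec p}(Q_0)$ for any admissible $\vec p$.
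\end{theorem}

Here is the idea in the plane. Suppose that $Du$ has average $F$ on a cube, and that $Ju$ oscillates there around $z=\det F$ with a small amplitude $t$ in a direction $\nu$. This costs energy about $t^2/|(\cof F)\nu|^2$. The average of this quantity over all directions is $t^2/|z|$, whatever $F$ is. We let the averages of $f$ over smaller and smaller cubes perform a random walk. Since the walk can cross zero, its total cost behaves like $\int_{-1}^1dz/|z|=\infty$.

\subsection{Representation by two Jacobians}
Changing the sign of one component changes the sign of the Jacobian. Hence $\text{(a)}\Longrightarrow\text{(b)}$ follows from the next result.

\begin{theorem}\label{thm:two}
Let $\vec p$ be admissible. For every $f\in H^p(\Rn)$ there are $u,v\in\dot W^{1,\vec p}(\Rn)$ such that
\[
f=Ju-Jv\quad\text{and}\quad\|\nabla u^i\|_{L^{p_i}}+\|\nabla v^i\|_{L^{p_i}}\lesssim\|f\|_{H^p}^{p/p_i},\quad i=1,\dots,n .
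\]
\end{theorem}

We construct $u$ and $v$ by induction on the height in a Calder\'on--Zygmund decomposition of $f$. At each height the same steep folding map is added to both $u$ and $v$. Its Jacobian cancels in the difference, and everything constructed earlier becomes a small perturbation of it. The equation can then be solved in the Lipschitz class up to errors on very small sets, which are passed on to greater heights.

\subsection{Applications}
The first application replaces the infinite sums of \cite{CRW} by finite ones.

\begin{theorem}\label{thm:CRW}
Let $q_1,q_2\in(1,\infty)$ and $\frac1p=\frac1{q_1}+\frac1{q_2}\le1$. Every $f\in H^p(\Rn)$ can be written as
\[
f=E_1\cdot B_1+E_2\cdot B_2=\sum_{l=1}^2\sum_{j=1}^n\big(g_{l,j}\,R_jh_l+h_l\,R_jg_{l,j}\big),
\]
where $E_l=(R_jh_l)_j$ is curl-free, $B_l=(g_{l,j})_j$ is divergence-free, and $\|h_l\|_{L^{q_1}}\|B_l\|_{L^{q_2}}\lesssim\|f\|_{H^p}$. If $n=2$, one div--curl product does not suffice.
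\end{theorem}

The second application classifies the quadratic null Lagrangians in the plane, and describes the functionals on the compact operators in \eqref{eq:Tb}.

\begin{theorem}\label{thm:plane}
The following statements hold.
\begin{enumerate}
\item[\textup{(1)}] Let $\omega$ be an alternating bilinear form on $\R^d$ and $1\le p<\infty$. Then $u\mapsto\omega(\partial_1u,\partial_2u)$ maps $\dot W^{1,2p}(\R^2;\R^d)$ onto $H^p(\R^2)$ if and only if $\omega$ has rank at least four.
\item[\textup{(2)}] Every bounded linear functional on $\CMO(\R^2)$ is the sum of two functionals $b\mapsto\langle T_bg,h\rangle$ with $g,h\in L^2(\R^2)$. In general two are needed.
\end{enumerate}
\end{theorem}

\subsection{Structure of the paper}
Section \ref{sec:pre} collects notation and standard lemmas. Theorem \ref{thm:one} is proved in Section \ref{sec:one} and Theorem \ref{thm:two} in Section \ref{sec:two}. These two sections are independent of each other. Section \ref{sec:app} contains the applications, and Appendix \ref{sec:tri} gives the triangulation used in Section \ref{sec:two}.

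\medskip
\noindent{\bf Remark.}
Several ideas are borrowed. Data which oscillate at widely separated scales were used in \cite{BK, McM}, and the function $z\log z$ in Section \ref{sec:walk} is the one which appears in M\"uller's theorem \cite{Mul} for nonnegative Jacobians. Lipschitz truncation goes back to \cite{AF}; we use it through the pointwise inequalities of \cite{Haj, KS}. Folding maps with prescribed boundary values appear in \cite{DMP}, and the correction of fluxes by bumps on faces is familiar from finite elements \cite{BR}. To the best of our knowledge, Theorems \ref{thm:one} and \ref{thm:two} are new. We do not decide whether every \emph{nonnegative} $L^p$ function, $1<p<\infty$, is a single Jacobian, nor whether one div--curl product suffices when $n\ge3$.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
\begin{itemize}
\item The rows of a matrix $X$ are $X^1,\dots,X^n$, its cofactor matrix is $\cof X$, and $X:Y:=\sum_iX^i\cdot Y^i$. The rows of $Du$ are $\nabla u^i$.
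\item $\Lip(u)$ is the Lipschitz constant of $u$ on $\Rn$, and $d_\Omega(x):=\dist(x,\Rn\setminus\Omega)$.
\item $\M$ is the Hardy--Littlewood maximal operator, and $\fint$ denotes an average.
\item For $\frac n{n+1}<p\le1$, an atom is a function $a$ supported in a ball $B$ with $|a|\le|B|^{-1/p}$ and $\int a=0$. The space $H^p(\Rn)$ consists of the distributions $\sum_l\lambda_la_l$ with atoms $a_l$ and $\sum_l|\lambda_l|^p<\infty$, and $\|f\|_{H^p}^p\simeq\inf\sum_l|\lambda_l|^p$; see \cite[Chapter III]{Ste}.
\item Implicit constants may depend on $n$ and the exponents. Further dependence is shown by subscripts.
\end{itemize}

\subsection{Distributional minors}
The next lemma is the compactness statement used in both proofs. It is classical for equal exponents (cf. \cite{Ball}).

\begin{lemma}\label{lem:minor}
Let $\vec p$ be admissible, let $Q$ be an open cube, and let $\mu$ be a minor whose rows are indexed by $I\subset\{1,\dots,n\}$. Then $u\mapsto\mu(Du)$ extends from smooth maps to a continuous map from $W^{1,\vec p}(Q)$ to the distributions on $Q$, and
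\[
|\langle\mu(Du),\varphi\rangle|\lesssim_{Q,\varphi}\prod_{i\in I}\|\nabla u^i\|_{L^{p_i}(Q)},\qquad\varphi\in C_c^\infty(Q).
\]
If $u_l\rightharpoonup u$ in $W^{1,\vec p}(Q)$, then $\mu(Du_l)\to\mu(Du)$ as distributions. If $\sum_{i\in I}1/p_i\le1$, the extension is the pointwise minor.
\end{lemma}

\begin{proof}
We use induction on $|I|$, the case $|I|=1$ being trivial. Choose $i\in I$ with the smallest $p_i$, and set $1/s:=\sum_{k\in I\setminus\{i\}}1/p_k$. Then
\[
\frac1s\le\Big(1-\frac1n\Big)\frac1p<1\quad\text{and}\quad\frac1{s'}>\frac1{p_i}-\frac1n .
\]
Thus $W^{1,p_i}(Q)$ embeds compactly into $L^{s'}(Q)$. For smooth $u$ we have $\int\mu(Du)\varphi=-\int u^i\mu_\varphi$, where $\mu_\varphi$ is the same minor with $\nabla u^i$ replaced by $\nabla\varphi$. We may subtract from $u^i$ its mean, so the estimate follows from the H\"older and Sobolev--Poincar\'e inequalities. The extension and the last assertion follow by density. If $u_l\rightharpoonup u$, then $u_l^i\to u^i$ in $L^{s'}(Q)$. The minors with rows in $I\setminus\{i\}$ are bounded in $L^s(Q)$, and so converge weakly there by induction. Hence we can pass to the limit in $\int u_l^i\mu_\varphi$.
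\end{proof}

\subsection{Technical lemmas}
We use Bogovski\u{\i}'s solution of the divergence equation; see \cite[Section III.3]{Gal}.

\begin{lemma}\label{lem:Bog}
Let $S$ be a ball or a simplex. There is a linear map $f\mapsto X$ such that, for every $s\in(1,\infty)$ and every $f\in L^s(S)$ with mean zero, $X\in W_0^{1,s}(S;\Rn)$, $\Div X=f$, and $\|DX\|_{L^s}\le C\|f\|_{L^s}$. The constant depends only on $n$, $s$, and the ratio of the diameter of $S$ to its inradius.
\end{lemma}

Let $V:\Rn\to\Rn$ be continuous. We say that a measurable function $g:\Rn\to[0,\infty]$ \emph{controls} $V$ if
\[
|V(x)-V(y)|\le|x-y|\,(g(x)+g(y))\quad\text{for all }x\ne y .
\]
If also $V\in W^{1,1}_{\rm loc}$, then $C_n\M(|DV|)$ controls $V$ (cf. \cite{Haj}).

\begin{lemma}\label{lem:trunc}
If $g$ controls $V$, then for $\lambda>0$ there are open sets $O_\lambda\subset\{g>\lambda\}$, decreasing in $\lambda$, and maps $V_\lambda$ such that $\Lip(V_\lambda)\le2\lambda$ and $V_\lambda=V$ off $O_\lambda$.
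\end{lemma}

\begin{proof}
The map $V$ is $2\lambda$-Lipschitz on the closure of $\{g\le\lambda\}$. Let $O_\lambda$ be the complement of this closure, and apply Kirszbraun's extension theorem.
\end{proof}

\section{Non-solvability of the Jacobian equation}\label{sec:one}

This section contains the proof of Theorem \ref{thm:one}. Fix an admissible $\vec p$, and define the convex function
\[
W(X):=\sum_{i=1}^n(1+|X^i|^2)^{p_i/2}.
\]
For $u\in W^{1,\vec p}(Q_0)$ we write
\[
F:=\int_{Q_0}Du,\qquad w(x):=u(x)-Fx,\qquad\Delta:=\int_{Q_0}W(Du)-W(F).
\]

\subsection{Initial reductions}
Assume that $\int_{Q_0}W(Du)\le M$. Then $|F|\le M$. The Hessian of $(1+|\xi|^2)^{p_i/2}$ is comparable to $(1+|\xi|)^{p_i-2}$ times the identity. Since $\int_{Q_0}Dw=0$, Taylor's formula gives
\begin{equation}\label{eq:gap}
\Delta\gtrsim_M\sum_{i=1}^n\int_{Q_0}|\nabla w^i|^2(1+|\nabla w^i|)^{p_i-2}\gtrsim\int_{Q_0}\frac{|Dw|^2}{1+|Dw|}.
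\end{equation}
If moreover $\Delta\le1$, we treat the sets $\{|\nabla w^i|\le1\}$ and $\{|\nabla w^i|>1\}$ separately and obtain
\begin{equation}\label{eq:norms}
\|\nabla w^i\|_{L^r(Q_0)}\lesssim_M\Delta^{\min\{1/r,\,1/2\}},\qquad1\le r\le p_i .
\end{equation}

\begin{lemma}\label{lem:lin}
There is $\gamma=\gamma(\vec p)>0$ such that, if $\int_{Q_0}W(Du)\le M$ and $\Delta\le1$, then
\[
|\langle Ju-\det F-\cof F:Dw,\ \varphi\rangle|\lesssim_{M,\varphi}\Delta^{\frac12+\gamma},\qquad\varphi\in C_c^\infty(Q_0).
\]
\end{lemma}

\begin{proof}
By multilinearity and density, the distribution on the left is a linear combination of minors $\mu(Dw)$ of order at least two, with coefficients bounded in terms of $M$. Let $I$ index the rows of such a minor. Set $\sigma:=\sum_{i\in I}1/p_i$ and $r_i:=p_i\min\{\sigma,1\}$ for $i\in I$. Then $1<r_i\le p_i$ and $\sum_{i\in I}1/r_i\ge1$. By H\"older's inequality if $\sigma\le1$, and by Lemma \ref{lem:minor} if $\sigma>1$,
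\[
|\langle\mu(Dw),\varphi\rangle|\lesssim_\varphi\prod_{i\in I}\|\nabla w^i\|_{L^{r_i}}\lesssim_M\Delta^{\sum_{i\in I}\min\{1/r_i,\,1/2\}} .
\]
If all $r_i\ge2$, the last exponent is at least $1$. Otherwise it exceeds $\frac12$, because $|I|\ge2$.
\end{proof}

For an integer $m\ge2$ we use the directions
\[
\nu_j:=\big(\cos\tfrac{\pi j}m,\ \sin\tfrac{\pi j}m,\ 0,\dots,0\big),\qquad j=1,\dots,m .
\]

\begin{lemma}\label{lem:dir}
If $|F|\le M$, then
\[
\frac1m\sum_{j=1}^m\frac1{(|(\cof F)\nu_j|+1/m)^2}\gtrsim_M\frac1{|\det F|+1/m}.
\]
\end{lemma}

\begin{proof}
Let $s_1\ge s_2$ be the singular values of the restriction of $\cof F$ to the plane of the first two coordinates. If $\lambda_1\ge\dots\ge\lambda_n$ are the singular values of $F$, those of $\cof F$ are the products $\prod_{k\ne i}\lambda_k$. The two largest of these have product $|\det F|\,\lambda_1\cdots\lambda_{n-2}$. Hence $s_1s_2\lesssim_M|\det F|$ and $s_1\lesssim_M1$, so that
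\[
(s_1+1/m)(s_2+1/m)\lesssim_M|\det F|+1/m .
\]
Let $\theta:=(s_2+1/m)/(s_1+1/m)\in(0,1]$, and let $e$ be a unit vector in that plane with $|(\cof F)e|=s_2$. At least $\theta m$ of the lines $\R\nu_j$ make an angle at most $\pi(\theta+1/m)$ with $\R e$. For these $j$,
\[
|(\cof F)\nu_j|\le s_2+\pi s_1(\theta+1/m)\lesssim_Ms_2+1/m .
\]
So the average in the lemma is $\gtrsim_M\theta(s_2+1/m)^{-2}=(s_1+1/m)^{-1}(s_2+1/m)^{-1}$.
\end{proof}

\subsection{The cost of one oscillation}
Fix a nonzero even function $\chi\in C_c^\infty((-\frac12,\frac12)^n)$ with $0\le\chi\le1$. Divide $Q_0$ into $m^n$ congruent cubes $P$ with centers $c_P$. Assign to each $P$ a direction $\nu_P\in\{\nu_1,\dots,\nu_m\}$, using every direction equally often. Define $\psi=\psi_m\in C_c^\infty(Q_0)$ by
\[
\psi(x):=\chi(y)\sin(m\,\nu_P\cdot y),\qquad y:=m(x-c_P),\quad x\in P .
\]
By oddness and the Riemann--Lebesgue lemma, there are $m_0\ge2$ and $c_0>0$, depending only on $\chi$, such that
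\begin{equation}\label{eq:psi}
|\psi|\le1,\qquad\int_P\psi=0,\qquad\fint_P\psi^2\ge c_0\qquad\text{for all }P\text{ and }m\ge m_0 .
\end{equation}
The essential point in the next result is that $c_M$ does not depend on $m$.

\begin{proposition}\label{pro:cost}
For every $M$ there is $c_M\in(0,1]$, and for every $m\ge m_0$ there is $t_0=t_0(M,m)>0$, with the following property. If $0<t\le t_0$, $|z|\le1$, $\int_{Q_0}W(Du)\le M$, and $Ju=z+t\psi$ in $Q_0$, then
\[
\Delta\ge\frac{c_M\,t^2}{|z|+1/m}.
\]
\end{proposition}

\begin{proof}
There is nothing to prove if $\Delta>mt^2$, so we may assume that $\Delta\le mt^2\le1$. By \eqref{eq:norms}, $\|Dw\|_{L^1}\lesssim_{M,m}t$. Apply Lemma \ref{lem:lin} with a fixed $\varphi$ of integral one. For small $t_0$ we obtain
\begin{equation}\label{eq:small}
|\det F-z|\le\frac1m\quad\text{and}\quad\beta_P:=\fint_P|Dw|\le1\quad\text{for all }P .
\end{equation}
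Next apply Lemma \ref{lem:lin} with $\varphi=\psi\mathbf 1_P$. By \eqref{eq:psi},
\begin{equation}\label{eq:test}
c_0t\le\Big|\fint_P\psi\ \cof F:Dw\Big|+C_{M,m}\,t^{1+2\gamma}.
\end{equation}
Write $\nu=\nu_P$, and let $\tau$ run over an orthonormal basis of $\nu^\perp$. Then
\[
\cof F:Dw=\partial_\nu w\cdot(\cof F)\nu+\sum_\tau\partial_\tau w\cdot(\cof F)\tau .
\]
The first term contributes at most $|(\cof F)\nu|\,\beta_P$ to the average in \eqref{eq:test}. For the others, set $\tilde w(y):=m\big(w(c_P+y/m)-\fint_Pw\big)$. Two integrations by parts give
\[
\fint_P\psi\,\partial_\tau w=-\int\tilde w\,\partial_\tau\chi\,\sin(m\nu\cdot y)\,dy=-\frac1m\int\partial_\nu(\tilde w\,\partial_\tau\chi)\cos(m\nu\cdot y)\,dy .
\]
By the Poincar\'e inequality, this is $O(\beta_P/m)$. For small $t_0$ the last term of \eqref{eq:test} can be absorbed, and therefore
\[
\beta_P\gtrsim_M\frac t{|(\cof F)\nu_P|+1/m}.
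\]
The function $s^2/(1+s)$ is convex. Hence \eqref{eq:gap}, Jensen's inequality on each $P$, \eqref{eq:small}, and Lemma \ref{lem:dir} yield
\[
\Delta\gtrsim_M\frac1{m^n}\sum_P\beta_P^2\gtrsim_M\frac{t^2}{|\det F|+1/m}\gtrsim\frac{t^2}{|z|+1/m}.\qedhere
\]
\end{proof}

\subsection{Separation of scales}
For an integer $L\ge2$, let $E_L$ be the operator which replaces a function by its averages over the $L^n$ congruent subcubes of $Q_0$. Compactness shows that the cost in Proposition \ref{pro:cost} is already visible at a finite resolution, whatever the Jacobian does at smaller scales.

\begin{proposition}\label{pro:finite}
Fix $M$, $m\ge m_0$, and $0<t\le t_0(M,m)$. The following holds for all sufficiently large $L$. If $|z|\le1$, $\int_{Q_0}W(Du)\le M$, and $Ju=f$ in $Q_0$, where $|f|\le1$ and $E_Lf=z+tE_L\psi$, then
\[
\int_{Q_0}W(E_LDu)-W\Big(\int_{Q_0}Du\Big)\ge\frac{c_M}2\,\frac{t^2}{|z|+1/m}.
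\]
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $(L_l,z_l,u_l,f_l)$ with $L_l\to\infty$. After subtracting constants from $u_l$ and passing to a subsequence, $z_l\to z$ and $u_l\rightharpoonup u$ in $W^{1,\vec p}(Q_0)$. For every test function $\varphi$ we have $E_{L_l}\varphi\to\varphi$ uniformly. Consequently $f_l\to z+t\psi$ as distributions, and $E_{L_l}Du_l\rightharpoonup Du$. By Lemma \ref{lem:minor}, $Ju=z+t\psi$. By weak lower semicontinuity, $\int_{Q_0}W(Du)\le M$ and $\Delta\le\frac12c_Mt^2/(|z|+1/m)$. This contradicts Proposition \ref{pro:cost}.
\end{proof}

\subsection{The random walk}\label{sec:walk}
Define
\[
\mathcal S(M):=\Big\{Ju:\ u\in W^{1,\vec p}(Q_0),\ \int_{Q_0}W(Du)\le M\Big\}.
\]
By Lemma \ref{lem:minor} and weak lower semicontinuity, $\mathcal S(M)$ is sequentially closed in the space of distributions.

\begin{proposition}\label{pro:walk}
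For every $M_0\ge1$ there is $f\in C_c^\infty(Q_0)$ with $|f|\le1$ and $f\notin\mathcal S(M_0)$.
\end{proposition}

\begin{proof}
Since $\mathcal S(M_0)$ is closed, it suffices to find a measurable $f\notin\mathcal S(M_0)$ with $|f|\le1$ and then approximate it. The parameters $M$ and $m$ will be chosen at the end. Given them, set $t:=\min\{t_0(M,m),1/m\}$. Take $L$ so large that Proposition \ref{pro:finite} applies and $\int_{Q_0}(E_L\psi)^2\ge c_0/2$. Let $\tilde\psi$ be the periodic extension of $E_L\psi$.

Let $\D_k$ be the partition of $Q_0$ into cubes of sidelength $L^{-k}$, and let $\E_k$ be the corresponding conditional expectation. Define
\[
f_0:=0,\qquad f_{k+1}(x):=f_k(x)+t\,\mathbf 1_{\{|f_k(x)|\le1/2\}}\,\tilde\psi(L^kx).
\]
This is a martingale with $|f_k|\le1$. It converges almost everywhere to a function $f$ with $\E_kf=f_k$. By orthogonality of the increments, $\sum_k|\{|f_k|\le1/2\}|<\infty$. Thus $\frac12\le|f|\le1$ almost everywhere. Set
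\[
\alpha_k:=\frac{t^2\,\mathbf 1_{\{|f_k|\le1/2\}}}{|f_k|+1/m}\quad\text{and}\quad A:=\sum_{k\ge0}\alpha_k .
\]
We claim that, for large $m$,
\begin{equation}\label{eq:A}
\int_{Q_0}A\ge c\log m\quad\text{and}\quad\|A\|_{L^2(Q_0)}\le C\log m ,
\end{equation}
where $c,C>0$ depend only on $c_0$. Indeed, consider
\[
h(z):=(|z|+1/m)\log(1+m|z|)-|z|,\qquad h''(z)=\frac1{|z|+1/m}.
\]
For large $m$ we have $0\le h\lesssim\log m$ on $[-1,1]$, and $h(z)\gtrsim\log m$ for $\frac12\le|z|\le1$. Since $t\le1/m$, the function $h''$ changes by a factor at most two over one step of the walk. Taylor's formula therefore gives
\[
\E_k\big[h(f_{k+1})-h(f_k)\big]\simeq\alpha_k .
\]
Summing, we obtain $\int A\simeq\int h(f)\simeq\log m$ and $\E_k\sum_{l\ge k}\alpha_l\lesssim\log m$. Hence
\[
\int A^2\le2\sum_k\int\alpha_k\,\E_k\sum_{l\ge k}\alpha_l\lesssim(\log m)^2 ,
\]
which proves \eqref{eq:A}.

Suppose now that $Ju=f$ and $\int_{Q_0}W(Du)\le M_0$. The set $B:=\{\sup_k\E_kW(Du)>M\}$ has measure at most $M_0/M$. Consider a cube $R\in\D_k$ which is not contained in $B$ and on which $|f_k|\le1/2$. Then $\fint_RW(Du)\le M$. If $x_R$ is its lower corner, Proposition \ref{pro:finite} applies to the map $y\mapsto L^ku(x_R+L^{-k}y)$, with $z$ the value of $f_k$ on $R$. It gives
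\[
\int_R\big(W(\E_{k+1}Du)-W(\E_kDu)\big)\ge\frac{c_M}2\int_R\alpha_k .
\]
On all other cubes of $\D_k$ the left side is nonnegative, by Jensen's inequality. Sum over $R$ and $k$. By \eqref{eq:A} and the Cauchy--Schwarz inequality,
\[
M_0\ge\frac{c_M}2\int_{Q_0\setminus B}A\ge\frac{c_M}2\Big(c-C\sqrt{M_0/M}\Big)\log m .
\]
Choose $M:=4C^2M_0/c^2$, and then $m$ so large that $c\,c_M\log m>4M_0$. This is a contradiction, so $f\notin\mathcal S(M_0)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:one}]
The set $\mathcal S(M)\cap\mathcal U$ is closed in $\mathcal U$. Let us show that it has empty interior. Let $g\in\mathcal U$ and $\varepsilon>0$. Since $g$ has a zero in $Q_0$, there are a cube $P=x_P+\ell Q_0\subset Q_0$ and a continuous function $g_0$ which vanishes on $P$ and satisfies $\|g-g_0\|_{L^\infty}\le\varepsilon$. For $f\in C_c^\infty(Q_0)$ with $|f|\le1$, the function
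\[
g_f(x):=g_0(x)+\varepsilon f((x-x_P)/\ell)
\]
is within $2\varepsilon$ of $g$. Suppose that $g_f=Ju$ with $\int_{Q_0}W(Du)\le M$. Take the map $y\mapsto\ell^{-1}u(x_P+\ell y)$ and divide its first component by $\varepsilon$. This shows that $f\in\mathcal S(M_0)$, where $M_0=M_0(M,\varepsilon,\ell)$ does not depend on $f$. By Proposition \ref{pro:walk}, some $g_f$ lies outside $\mathcal S(M)$.

Every admissible space $W^{1,\vec p}(Q_0)$ is contained in an admissible one with rational exponents. Hence the Jacobians in $\mathcal U$ form a countable union of closed sets with empty interior, and Baire's theorem completes the proof.
\end{proof}

\section{Representation by two Jacobians}\label{sec:two}

We turn to Theorem \ref{thm:two}. Throughout this section we fix
\begin{equation}\label{eq:r}
r>\max\{n,4p_*\},\qquad\text{where }p_*:=\max_ip_i .
\end{equation}

\subsection{Data on open sets}
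Let $\Omega$ be a bounded open set. Let $\A(\Omega)$ consist of the functions $a$ on $\Rn$ for which there are a number $A$ and a vector field $Y$ with
\[
|a|\le A\mathbf 1_\Omega,\qquad a=\Div Y,\qquad|Y|\le A\,d_\Omega .
\]
The infimum of such $A$ is denoted by $\|a\|_{\A(\Omega)}$. This norm is countably subadditive, and it does not increase when $\Omega$ is enlarged. Since $d_\Omega\lesssim|\Omega|^{1/n}$,
\begin{equation}\label{eq:weak}
|\langle a,\varphi\rangle|\lesssim\|a\|_{\A(\Omega)}\,|\Omega|^{1+\frac1n}\,\|\nabla\varphi\|_{L^\infty}.
\end{equation}

A Lipschitz function $w$ which vanishes off $\Omega$ satisfies $|w|\le\Lip(w)\,d_\Omega$, and $\nabla w=0$ almost everywhere off $\Omega$. Moreover, the rows of $\cof DU$ are divergence-free for every Lipschitz map $U$. It follows that
\begin{equation}\label{eq:det}
\|\Div X\|_{\A(\Omega)}\lesssim\Lip(X),\qquad\|\det(\nabla w_1,\dots,\nabla w_n)\|_{\A(\Omega)}\lesssim\prod_{i=1}^n\Lip(w_i),
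\end{equation}
provided that $X$, and at least one of the $w_i$, vanish off $\Omega$. The linearization of $J$ at a Lipschitz map $U$ is
\[
\mathcal L_UV:=\cof DU:DV=\Div\big((\cof DU)^{\mathsf T}V\big).
\]

\subsection{The linearized equation at a folding map}
Let $\T$ be the triangulation of $\Omega$ given by Lemma \ref{lem:tri}. Each of its $n$-simplices has one vertex of each of the types $0,1,\dots,n$. Let $e_1,\dots,e_n$ be the standard basis and $e_0:=0$. Define $\Theta=\Theta_\Omega$ to be affine on each simplex and zero off $\Omega$, with
\[
\Theta(x):=d_\Omega(x)\,e_i\quad\text{at every vertex $x$ of type $i$}.
\]
On a simplex with vertices $x_0,\dots,x_n$, ordered by type, $D\Theta$ maps $x_i-x_0$ to $d_\Omega(x_i)e_i$. By Lemma \ref{lem:tri},
\begin{equation}\label{eq:fold}
|D\Theta|+|(D\Theta)^{-1}|\le C_n\quad\text{almost everywhere in }\Omega .
\end{equation}
Since also $|\Theta|\lesssim d_\Omega$, there is $C_1=C_1(n)\ge1$ such that $\Lip(\Theta)+1\le C_1$.

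\begin{lemma}\label{lem:solve}
There is $\delta=\delta(n,r)\in(0,1]$ with the following property. If $\Lip(U-\Theta)\le\delta$ and $\|a\|_{\A(\Omega)}\le A$, then there is a continuous map $V\in W^{1,r}(\Rn;\Rn)$, vanishing off $\Omega$, such that $\mathcal L_UV=a$. Moreover, $V$ is controlled by a function $g$ which vanishes off $\Omega$ and satisfies $\|g\|_{L^r}\lesssim A|\Omega|^{1/r}$. The constants do not depend on $\Omega$.
\end{lemma}

\begin{proof}
In this proof, we say that a function $a$ on $\Omega$ has \emph{size} $A$ if $\fint_S|a|^r\le A^r$ for every $n$-simplex $S\in\T$, and $a=\Div Y$ in $\Omega$ for some $Y$ with $|Y|\le A\,d_\Omega$. A map $V\in W^{1,r}_{\rm loc}(\Omega;\Rn)$ has size $A$ if $\fint_S|DV|^r\le A^r$ for every $S$, and $|V|\le A\,d_\Omega$.

\smallskip
\noindent{\bf Step I: $U=\Theta$.} Let $a=\Div Y$ have size $A$. Every $(n-1)$-face $E$ belongs to exactly two $n$-simplices. Fix a unit normal $\nu_E$ for it. Mollify $Y$, apply the divergence theorem on each simplex, and pass to a diagonal subsequence. This produces numbers $\kappa_E$ such that
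\[
|\kappa_E|\lesssim A(\diam E)^n\quad\text{and}\quad\int_Sa=\sum_{E\subset\partial S}\pm\kappa_E ,
\]
where the sign is positive when $\nu_E$ points out of $S$.

Let $\phi_E$ be the product of the piecewise affine hat functions of the vertices of $E$. It is supported in the two simplices containing $E$, it vanishes on all other $(n-1)$-faces, and $\int_E\phi_E\simeq(\diam E)^{n-1}$. The vector $\xi_E:=(\cof D\Theta)\nu_E$ involves only the derivatives of $\Theta$ tangent to $E$, so it is the same on both sides of $E$. By \eqref{eq:fold}, $|\xi_E|\simeq1$. Set
\[
V':=\sum_E\frac{\kappa_E}{\int_E\phi_E}\,\frac{\xi_E}{|\xi_E|^2}\,\phi_E .
\]
Then $|DV'|\lesssim A$ and $|V'|\lesssim A\,d_\Omega$. By the divergence theorem, $\int_S\mathcal L_\Theta V'=\int_Sa$ for every $S$.

On each $S$, Lemma \ref{lem:Bog} gives $X_S\in W_0^{1,r}(S;\Rn)$ with $\Div X_S=a-\mathcal L_\Theta V'$ and $\fint_S|DX_S|^r\lesssim A^r$. Since $r>n$, we also have $|X_S|\lesssim A\diam S$. The matrix $\cof D\Theta$ is constant on $S$. Therefore
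\[
V:=V'+\sum_S\big((\cof D\Theta)^{\mathsf T}\big)^{-1}X_S
\]
has size $CA$ and solves $\mathcal L_\Theta V=a$ in $\Omega$.

\smallskip
\noindent{\bf Step II: general $U$.} With $V$ from Step I, the error
\[
a-\mathcal L_UV=(\cof D\Theta-\cof DU):DV=\Div\big((\cof D\Theta-\cof DU)^{\mathsf T}V\big)
\]
has size $C\delta A\le A/2$ if $\delta$ is small. Iterating and summing the geometric series, we find a map of size $CA$, again called $V$, with $\mathcal L_UV=a$ in $\Omega$.

This map is continuous, belongs to $W^{1,r}(\Omega)$, and tends to zero at $\partial\Omega$. Hence its extension by zero lies in $W^{1,r}(\Rn)$, with $\|DV\|_{L^r}\lesssim A|\Omega|^{1/r}$. If $x\in\Omega$ and $y\notin\Omega$, then $|V(x)|\lesssim A|x-y|$. Thus $g:=C(A+\M(|DV|))\mathbf 1_\Omega$ controls $V$, and the maximal theorem gives the bound for $g$.
\end{proof}

\subsection{A Newton iteration with truncation}
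The next result is the inductive step of the construction.

\begin{proposition}\label{pro:step}
Let $\varepsilon>0$ be sufficiently small in terms of $n$ and $r$. Let $\Omega$ be a bounded open set, and suppose that
\[
\Lip(u)\le\varepsilon,\qquad\Lip(v)\le\varepsilon,\qquad\|a\|_{\A(\Omega)}\le\varepsilon .
\]
Then there are $C_1$-Lipschitz maps $u',v'$ which equal $u,v$ off $\Omega$, open sets $O_j\subset\Omega$, and functions $b_j$, $j\ge1$, such that
\begin{equation}\label{eq:step}
Ju'-Jv'=Ju-Jv+a-\sum_{j\ge1}b_j ,
\end{equation}
\begin{equation}\label{eq:bj}
\|b_j\|_{\A(O_j)}\le\varepsilon^{-j/4},\qquad|O_j|\lesssim\varepsilon^{jr/4}|\Omega| .
\end{equation}
The implicit constant depends only on $n$ and $r$.
\end{proposition}

\begin{proof}
Set $v':=v+\Theta$, $U_0:=u+\Theta$, and
\[
a_0:=a+(Ju-Jv)-(JU_0-Jv').
\]
Expand $JU_0-Jv'$ by multilinearity in the rows. The two terms $J\Theta$ cancel. So $a_0-a$ is a sum of determinants, each having at least one row from $D\Theta$ and at least one row from $Du$ or $Dv$. By \eqref{eq:det}, $\|a_0\|_{\A(\Omega)}\le C_2\varepsilon$ for some $C_2=C_2(n)$. Put
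\[
\varepsilon_l:=2^{-l}C_2\varepsilon\quad\text{and}\quad\lambda_{l,j}:=\varepsilon_l^{3/4}\varepsilon^{-j/4},\qquad l,j\ge0 .
\]

We construct $U_l$ and $a_l$ such that $U_l=u$ off $\Omega$,
\[
\Lip(U_l-\Theta)\le\varepsilon+2\sum_{i<l}\varepsilon_i^{3/4}\le\delta,\quad\text{and}\quad\|a_l\|_{\A(\Omega)}\le\varepsilon_l .
\]
Given $U_l$ and $a_l$, solve $\mathcal L_{U_l}V_l=a_l$ by Lemma \ref{lem:solve}. Apply Lemma \ref{lem:trunc} to $V_l$ at the height $\lambda_{l,j}$, and call the resulting map and open set $V_{l,j}$ and $O_{l,j}$. Then $O_{l,j}\subset\Omega$, the map $V_{l,j}$ vanishes off $\Omega$, and by Chebyshev's inequality
\begin{equation}\label{eq:Olj}
|O_{l,j}|\lesssim(\varepsilon_l/\lambda_{l,j})^r|\Omega|\lesssim2^{-lr/4}\varepsilon^{(j+1)r/4}|\Omega| .
\end{equation}
Define
\[
U_{l+1}:=U_l+V_{l,0}\quad\text{and}\quad a_{l+1}:=JU_l+\mathcal L_{U_l}V_{l,0}-JU_{l+1}.
\]
Each determinant in the expansion of $a_{l+1}$ has at least two rows from $DV_{l,0}$. By \eqref{eq:det},
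\[
\|a_{l+1}\|_{\A(\Omega)}\le C\varepsilon_l^{3/2}\le\varepsilon_{l+1}
\]
for small $\varepsilon$. This completes the construction. The maps $U_l$ converge in the Lipschitz norm to a map $u'$ which equals $u$ off $\Omega$, and $\Lip(u')\le\Lip(\Theta)+\delta\le C_1$.

It remains to collect the truncation errors. For $j\ge1$ set
\[
b_{l,j}:=\mathcal L_{U_l}(V_{l,j}-V_{l,j-1}).
\]
The map $V_{l,j}-V_{l,j-1}$ vanishes off $O_{l,j-1}$, so \eqref{eq:det} gives $\|b_{l,j}\|_{\A(O_{l,j-1})}\lesssim\lambda_{l,j}$. By \eqref{eq:Olj}, $DV_{l,j}\to DV_l$ in $L^1$ as $j\to\infty$, and $\sum_{l,j}\|b_{l,j}\|_{L^1}<\infty$. Hence
\[
JU_{l+1}+a_{l+1}=JU_l+\mathcal L_{U_l}V_{l,0}=JU_l+a_l-\sum_{j\ge1}b_{l,j}.
\]
Summing over $l$ gives \eqref{eq:step} with $b_j:=\sum_lb_{l,j}$. Let $O_j:=\bigcup_lO_{l,j-1}$. Then $\|b_j\|_{\A(O_j)}\lesssim\varepsilon^{3/4}\varepsilon^{-j/4}$. Together with \eqref{eq:Olj}, this proves \eqref{eq:bj} for small $\varepsilon$.
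\end{proof}

\subsection{Induction on the height}
We first write the datum as a divergence.

\begin{lemma}\label{lem:data}
Let $\frac n{n+1}<p<\infty$. Every $f$ with $\|f\|_{H^p}\le1$ is the distributional limit of a sequence of functions $\Div X$, where $X$ is continuous and compactly supported, and is controlled by a function $g$ with bounded support and $\|g\|_{L^p}\lesssim1$.
\end{lemma}

\begin{proof}
Let $a$ be a bounded function with mean zero, supported in a ball $B$ of radius $\rho$. Let $X$ be given by Lemma \ref{lem:Bog} and extended by zero. It is continuous, and $g_0:=C_n\M(|DX|)$ controls it. Comparing $x\in B$ with the points of $2B\setminus B$, we get $|X(x)|\lesssim\rho\,(g_0(x)+\fint_{2B}g_0)$. Therefore
\[
g:=C\Big(g_0+\fint_{2B}g_0\Big)\mathbf 1_{2B}
\]
also controls $X$, and $\|g\|_{L^s}\lesssim_s\|a\|_{L^s}$ for $1<s<\infty$.

If $p>1$, such functions $a$ are dense in $L^p(\Rn)$, and we are done. If $p\le1$, take the partial sums of an atomic decomposition $f=\sum_l\lambda_la_l$ with $\sum_l|\lambda_l|^p\lesssim1$. Let $X_l$ and $g_l$ correspond to the atom $a_l$. The bound for $s=2$ and H\"older's inequality give $\|g_l\|_{L^p}\lesssim1$. The finite sum $\sum_l\lambda_lX_l$ is controlled by $g:=\sum_l|\lambda_l|g_l$, and $\|g\|_{L^p}^p\lesssim\sum_l|\lambda_l|^p$.
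\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:two}]
By rescaling the components we may assume that $\|f\|_{H^p}=1$. In view of Lemmas \ref{lem:minor} and \ref{lem:data}, it suffices to solve
\[
Ju-Jv=\Div X\quad\text{with}\quad\|\nabla u^i\|_{L^{p_i}}+\|\nabla v^i\|_{L^{p_i}}\lesssim1 ,
\]
for $X$ and $g$ as in Lemma \ref{lem:data}. Indeed, after subtracting constants, a subsequence of such solutions converges weakly on every cube, and the limit solves the equation for $f$. Let $B$ be an open ball off which $X$ and $g$ vanish.

\smallskip
\noindent{\bf Step I: parameters.} For $\varepsilon$ as in Proposition \ref{pro:step}, set
\[
K:=(C_1/\varepsilon)^{p_*/p}\quad\text{and}\quad\Lambda_k:=\operatorname{diag}\big(K^{kp/p_1},\dots,K^{kp/p_n}\big),\quad k\in\mathbb Z .
\]
Then $\det\Lambda_k=K^k$, and $\Lambda_k^{-1}\Lambda_{k-1}$ has operator norm $\varepsilon/C_1$. Since $p_*/p\ge n\ge2$, we have $K\ge\varepsilon^{-2}$. Let $C_3$ be the implicit constant in \eqref{eq:bj}. By \eqref{eq:r}, we can fix $\varepsilon$ so small that
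\begin{equation}\label{eq:par}
\varepsilon^{-j/4}\le2^{-j-1}\varepsilon K^j\quad(j\ge1)\qquad\text{and}\qquad C_3\sum_{j\ge1}K^{jp}\varepsilon^{jr/4}\le\frac12 .
\end{equation}
From now on, constants may depend on $\varepsilon$.

\smallskip
\noindent{\bf Step II: decomposition of the datum.} Choose $k_0\in\mathbb Z$ with $K^{k_0p}|B|\le1$. For $k\ge k_0$, apply Lemma \ref{lem:trunc} to $X$ at the height $c\varepsilon K^k$, where $c=c(n)$ is small. Call the resulting map $X_k$ and the open set $G_{k+1}$. Set also $X_{k_0-1}:=0$ and $G_{k_0}:=B$. Then $X_k-X_{k-1}$ vanishes off $G_k\subset B$. By \eqref{eq:det} and the bound for $g$,
\begin{equation}\label{eq:Gk}
\|\Div(X_k-X_{k-1})\|_{\A(G_k)}\le\frac\varepsilon2K^k\quad\text{and}\quad\sum_{k\ge k_0}K^{kp}|G_k|\lesssim1 .
\end{equation}
In particular, $\|X_k-X_{k-1}\|_{L^1}\lesssim K^k|G_k|^{1+1/n}\lesssim K^{-k\eta}$, where
\[
\eta:=p\Big(1+\frac1n\Big)-1>0 .
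\]
Since $X_k=X$ off $G_{k+1}$ and $|G_{k+1}|\to0$, it follows that $X_k\to X$ in $L^1$.

\smallskip
\noindent{\bf Step III: the induction.} Start with $u_{k_0-1}=v_{k_0-1}=0$. For $k\ge k_0$ we construct maps $u_k,v_k$ such that $\Lambda_k^{-1}u_k$ and $\Lambda_k^{-1}v_k$ are $C_1$-Lipschitz. We also construct open sets $O_j^k\subset B$ and errors $b_j^k$, $j\ge1$, such that
\begin{equation}\label{eq:err}
\|b_j^k\|_{\A(O_j^k)}\le2^{-j-1}\varepsilon K^{k+j}.
\end{equation}
The error $b_j^k$ will be corrected at stage $k+j$. Suppose that the stages before $k$ are complete, and set
\[
\Omega_k:=G_k\cup\bigcup_{j=1}^{k-k_0}O_j^{k-j},\qquad a^k:=\Div(X_k-X_{k-1})+\sum_{j=1}^{k-k_0}b_j^{k-j}.
\]
By \eqref{eq:Gk} and \eqref{eq:err}, $\|a^k\|_{\A(\Omega_k)}\le\varepsilon K^k$. Thus Proposition \ref{pro:step} applies on $\Omega_k$ to $\Lambda_k^{-1}u_{k-1}$, $\Lambda_k^{-1}v_{k-1}$, and $K^{-k}a^k$. Multiply the resulting maps by $\Lambda_k$ and the errors by $K^k$. We obtain $u_k,v_k$, equal to $u_{k-1},v_{k-1}$ off $\Omega_k$, with
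\begin{equation}\label{eq:stage}
Ju_k-Jv_k=Ju_{k-1}-Jv_{k-1}+a^k-\sum_{j\ge1}b_j^k,\qquad|O_j^k|\le C_3\varepsilon^{jr/4}|\Omega_k| .
\end{equation}
The bound \eqref{eq:err} follows from \eqref{eq:bj} and \eqref{eq:par}.

\smallskip
\noindent{\bf Step IV: convergence.} By \eqref{eq:par} and \eqref{eq:stage}, for every $k_1\ge k_0$,
\[
\sum_{k=k_0}^{k_1}K^{kp}|\Omega_k|\le\sum_{k=k_0}^{k_1}K^{kp}|G_k|+\frac12\sum_{k=k_0}^{k_1}K^{kp}|\Omega_k| .
\]
Therefore
\begin{equation}\label{eq:Om}
\sum_{k\ge k_0}K^{kp}|\Omega_k|\lesssim1 .
\end{equation}
We have $|\nabla u_k^i-\nabla u_{k-1}^i|\lesssim K^{kp/p_i}\mathbf 1_{\Omega_k}$. A sum of distinct terms of a geometric progression is comparable to the largest one, so
\[
\int_{\Rn}\Big(\sum_{k\ge k_0}|\nabla u_k^i-\nabla u_{k-1}^i|\Big)^{p_i}\lesssim\sum_{k\ge k_0}K^{kp}|\Omega_k|\lesssim1 .
\]
The same holds for $v_k$, and all these maps vanish off $B$. Hence $u_k\to u$ and $v_k\to v$ in $W^{1,\vec p}$, and $u,v$ satisfy the required bounds.

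Finally, summing \eqref{eq:stage} gives
\[
Ju_k-Jv_k=\Div X_k-\sum_{l>k}\ \sum_{j=l-k}^{l-k_0}b_j^{l-j}.
\]
By \eqref{eq:err}, the inner sum has norm at most $\varepsilon K^l$ in $\A(\Omega_l)$. By \eqref{eq:weak} and \eqref{eq:Om}, the pairing of the double sum with a test function $\varphi$ is therefore
\[
\lesssim_\varphi\sum_{l>k}K^l|\Omega_l|^{1+\frac1n}\lesssim\sum_{l>k}K^{-l\eta},
\]
which tends to zero as $k\to\infty$. By Lemma \ref{lem:minor}, $Ju-Jv=\Div X$. This completes the proof of Theorem \ref{thm:two}, and hence of Theorem \ref{thm:main}.
\end{proof}

\section{Applications}\label{sec:app}

We use the following standard fact. For $1<q<\infty$, the gradient fields in $L^q(\Rn;\Rn)$ are exactly the fields $E=(R_jh)_j$ with $h\in L^q(\Rn)$. Here $h=-\sum_jR_jE_j$, so that $\|h\|_{L^q}\simeq\|E\|_{L^q}$.

\subsection{Finite factorization}
\begin{proof}[\bf Proof of Theorem \ref{thm:CRW}]
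Apply Theorem \ref{thm:main} (b) with $N=2$, $p_1=q_1$, and $p_2=\dots=p_n=(n-1)q_2$. Since $p\ge1$, the Jacobians are pointwise determinants. Expanding along the first row, $Ju_l=E_l\cdot B_l$, where $E_l:=\nabla u_l^1$ and $B_l$ is the first row of $\cof Du_l$. The field $B_l=(g_{l,j})_j$ is divergence-free, and H\"older's inequality gives $\|E_l\|_{L^{q_1}}\|B_l\|_{L^{q_2}}\lesssim\|f\|_{H^p}$. Write $E_l=(R_jh_l)_j$. Since $\sum_jR_jg_{l,j}=0$,
\[
E_l\cdot B_l=\sum_{j=1}^n\big(g_{l,j}\,R_jh_l+h_l\,R_jg_{l,j}\big).
\]
If $n=2$, every divergence-free field is a rotated gradient. A div--curl product is then a Jacobian, and the last assertion follows from Theorem \ref{thm:main}.
\end{proof}

\subsection{Null Lagrangians and compact commutators}
\begin{proof}[\bf Proof of Theorem \ref{thm:plane}]
If $\omega$ has rank $2N$, then in suitable linear coordinates $\omega=\sum_{l=1}^Ndy_{2l-1}\wedge dy_{2l}$. So the range of $u\mapsto\omega(\partial_1u,\partial_2u)$ is the set of sums of $N$ Jacobians. It is contained in $H^p(\R^2)$, by H\"older's inequality for $p>1$ and by \cite{CLMS} for $p=1$. Now (1) follows from Theorem \ref{thm:main}.

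The dual of $\CMO(\R^2)$ is $H^1(\R^2)$ \cite{CW}. By \eqref{eq:Tb}, the functionals $b\mapsto\langle T_bg,h\rangle$ correspond exactly to the Jacobians of maps in $\dot W^{1,2}(\R^2;\R^2)$. So (2) is the case $\vec p=(2,2)$ of Theorem \ref{thm:main}.
\end{proof}

\appendix

\section{A Whitney triangulation}\label{sec:tri}

Triangulations of this kind are well known (cf. \cite{Zim}). We include the construction because we need the labelling of the vertices.

\begin{lemma}\label{lem:tri}
Every bounded open set $\Omega\subset\Rn$ has a locally finite triangulation $\T$ with the following properties, where the constants depend only on $n$.
\begin{enumerate}
\item[\textup{(1)}] For every $n$-simplex $S$, the inradius of $S$ is $\gtrsim\diam S$, and $d_\Omega\simeq\diam S$ on $S$.
\item[\textup{(2)}] The vertices can be given types in $\{0,\dots,n\}$ so that every $n$-simplex has one vertex of each type.
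\end{enumerate}
\end{lemma}

\begin{proof}
Take a Whitney decomposition of $\Omega$ into closed dyadic cubes. It is locally finite, the diameter of each cube is comparable to its distance from $\partial\Omega$, and the sidelengths of touching cubes differ by a factor at most four. For $x\in\Omega$, let $\ell(x)$ be the least sidelength of a Whitney cube containing $x$. The \emph{cell} of $x$ is the relatively open face, of any dimension, of the dyadic grid of mesh $\ell(x)$ which contains $x$.

Let $\ell$ be a power of two. We have $\ell(x)<\ell$ exactly when some closed dyadic cube of sidelength $\ell$ containing $x$ is not contained in a Whitney cube. We have $\ell(x)\le\ell$ exactly when some such cube is not strictly contained in a Whitney cube. Both conditions depend only on the face of the grid of mesh $\ell$ which contains $x$. Hence $\ell(\cdot)$ is constant on each cell, and the cells partition $\Omega$. The relative boundary of a cell of mesh $\ell$ is a finite union of cells of lower dimension, with mesh between $\ell/4$ and $\ell$.

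Triangulate the cells by induction on their dimension, joining the center of each cell to the simplices in its boundary. The vertices of an $n$-simplex are the centers of cells of dimensions $0,1,\dots,n$. We take these dimensions as the types, which gives (2). These vertices lie in one Whitney cube, say of sidelength $\ell$, and belong to $\frac\ell8\mathbb Z^n$. So only finitely many simplices occur up to translation and dilation, and $\diam S\simeq\ell$. This gives (1).
\end{proof}

\end{document}
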